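\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\W}{{\mathbb W}}
\newcommand{\Pp}{\mathsf{P}}
\newcommand{\E}{\mathsf{E}\,}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\title[One force -- one solution in every dimension]{One force -- one solution for the Burgers equation with compound Poisson forcing in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the inviscid Burgers equation on $\R^d$ forced by a homogeneous compound Poisson process whose marks have a power tail of arbitrarily high order. For every $d$ and every $v\in\R^d$, we prove that, with probability one, all one-sided action minimizers with asymptotic velocity $v$ coalesce, and that there is a unique stationary solution with average velocity $v$, which is a one-point attractor. For lighter tails, the same holds provided that the action fluctuates polynomially along some sequence of times.
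\end{abstract}

\maketitle

\section{Introduction and the main results}\label{sec:intro}

Let $d\ge1$ and let $\omega=\{(t_i,x_i,\xi_i)\}$ be a Poisson point field in $\R\times\R^d\times(0,\infty)$ with intensity $dt\,dx\,\nu(d\xi)$, where $\nu$ is a finite nonzero measure. We always assume that
\begin{equation}\label{eq:moment}
\int\xi^{2d+3}\,\nu(d\xi)<\infty.
\end{equation}
We call $(t_i,x_i)$ a Poisson point and $\xi_i$ its mark. The action of an absolutely continuous path $\gamma:[s,t]\to\R^d$ is
\[
A(\gamma)=\Ec(\gamma)-\sum_{i:\ s\le t_i<t,\ \gamma(t_i)=x_i}\xi_i,\qquad \Ec(\gamma)=\frac12\int_s^t|\dot\gamma|^2.
\]
Let $A(s,y;t,x)$ be the least action of a path from $(s,y)$ to $(t,x)$. A path attaining it is a \emph{minimizer}. The inviscid Burgers equation with this forcing evolves a velocity potential $W$ by
\[
\Phi^{s,t}W(x)=\inf_{y\in\R^d}\{W(y)+A(s,y;t,x)\},
\]
and the velocity field is the gradient of the potential. For $d=1$ and $\nu=\delta_1$, this is the model of Bakhtin, Cator and Khanin~\cite{BCK}. A \emph{global solution} is a function $U$ on $\R\times\R^d$ with $U(t,\cdot)=\Phi^{s,t}U(s,\cdot)$ for all $s<t$. A \emph{one-sided minimizer} is a path $\gamma$ on a half-line $(-\infty,t]$ whose restrictions to compact intervals are minimizers. Its \emph{asymptotic velocity} is $\lim_{s\to-\infty}\gamma(s)/s$.

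\medskip

Bakhtin and Li~\cite{BL} showed that the integral curves of a stationary mixing vector field may have no asymptotic direction. One of their motivations was the straightness of optimal paths in random Hamilton--Jacobi equations. There, straightness is the first step towards the \emph{one force -- one solution principle}: for each average velocity, the past of the forcing should determine exactly one stationary solution, and this solution should attract the others.

The principle is known on tori \cite{EKMS,IK} and on the line \cite{BCK,Bak,BL2}, see also \cite{DGR}. For $d\ge3$, positive viscosity and weak forcing, there is a perturbative theory~\cite{Kif}. Bakhtin and Khanin~\cite{BK} conjectured that the principle holds in every dimension. To our knowledge, it has not been proved for the inviscid equation on $\R^d$, $d\ge2$, with any homogeneous forcing of short range.

The obstacle is the coalescence of one-sided minimizers. Its proofs, beginning with \cite{LN}, use the ordering of paths in the plane. In higher dimensions, paths can avoid each other; see \cite{Ale2} for conditional results on the analogous problem in first passage percolation. The recent advances on geodesics in \cite{OAI} are planar, and the multidimensional results of \cite{BE} concern the shape function.

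The goal of this paper is to prove coalescence, and with it the principle, in every dimension. Let $\W_v$ be the set of continuous functions $W$ on $\R^d$ with $W(x)=v\cdot x+o(|x|)$ as $|x|\to\infty$.

\begin{theorem}\label{th:main}
Suppose that
\begin{equation}\label{eq:tail}
\int\xi^q\,\nu(d\xi)=\infty\quad\text{for some } q<\infty.
\end{equation}
Then, for every $d\ge1$ and $v\in\R^d$, the following holds with probability $1$.
\begin{enumerate}[\rm(a)]
\item For every compact $\Kc\subset\R\times\R^d$, there are $\delta,T_0>0$ and a Poisson point $o$ such that every minimizer from a point $(-T,y)$ with $T\ge T_0$, $|y+vT|\le\delta T$, to a point of $\Kc$ passes through $o$.
\item Every one-sided minimizer has an asymptotic velocity. Every space-time point is the endpoint of a one-sided minimizer with asymptotic velocity $v$, and any two one-sided minimizers with this velocity coincide at all sufficiently early times.
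\item The limit
\[
U_v(t,x)=\lim_{T\to\infty}\big[A(-T,-vT;t,x)-A(-T,-vT;0,0)\big]
\]
exists and is a global solution, and $U_v(t,\cdot)\in\W_v$ for all $t$.
\item Let $T_n\to\infty$, and let continuous functions $W_n$ satisfy
\begin{equation}\label{eq:basin}
\sup_y\frac{|W_n(y)-v\cdot y|}{T_n+|y|}\to0
\end{equation}
(for example, $W_n=W\in\W_v$). Then, for every compact $\Kc$ and all large $n$,
\[
\Phi^{-T_n,t}W_n(x)-\Phi^{-T_n,0}W_n(0)=U_v(t,x),\qquad (t,x)\in\Kc.
\]
\end{enumerate}
The increments of $U_v$ are stationary in space-time, and $U_v(t,\cdot)-U_v(t,0)$ is determined by the forcing before time $t$. If $U$ is any random global solution for which $U(-n,\cdot)-U(-n,0)$, $n\in\N$, are identically distributed elements of $\W_v$, then $U-U_v$ is almost surely constant.
\end{theorem}

Thus the theorem covers Pareto marks with any exponent greater than $2d+3$, and any bounded marks after an arbitrarily small admixture of such marks. Condition~\eqref{eq:tail} enters only through a crude lower bound on fluctuations. Let $A_t=A(0,0;t,0)$ and $g=-\lim_{t\to\infty}\E A_t/t$.

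\begin{theorem}\label{th:general}
All conclusions of Theorem~\ref{th:main} hold if \eqref{eq:tail} is replaced by
\begin{equation}\label{eq:fluct}
\limsup_{t\to\infty}t^{-a}\,\E|A_t+gt|=\infty\quad\text{for some } a>0.
\end{equation}
\end{theorem}

Lemma~\ref{lem:tail} shows that \eqref{eq:tail} implies \eqref{eq:fluct}. We do not prove \eqref{eq:fluct} for marks with all moments finite, so for those the result is conditional.

The idea is to replace planarity by a correlation inequality. A path of exceptionally low action in a time slab lowers the action of every minimizer crossing the slab nearby. Two disjoint exceptional paths are much less likely than one, so with positive probability all these minimizers meet. For this to work, the action must have a nondegenerate tail on the very scale that governs the wandering of minimizers. We prove this along a sequence of scales, without knowing the scaling exponents or that they exist.

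Section~\ref{sec:action} selects the scales and estimates the action. Section~\ref{sec:long} proves the theorems. Section~\ref{sec:discussion} compares the argument with earlier work and lists what it leaves open.

\section{The action and its fluctuations}\label{sec:action}

We complete the probability space, so that suprema over endpoints are measurable. Constants $C,c>0$ may change from line to line.

\begin{lemma}\label{lem:linear}
Let $\Lambda(t)$ be the supremum of $\sum(1+\xi_i^2)-\Ec(\gamma)/2$ over paths on $[0,t]$ starting at $0$, the sum being over the Poisson points on $\gamma$. Then $\E\Lambda(t)\le Ct$.
\end{lemma}

\begin{proof}
Consider first a Poisson field in $\R\times\R^d$ of constant intensity $\rho$. Let $S$ be the supremum over the same paths of the number of points visited minus $\theta\Ec(\gamma)$, and put $D=1+d/2$. We bound $e^S$ by a sum over time-ordered $k$-tuples of points. The Mecke formula and Gaussian integration give
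\[
\E e^S\le\sum_{k\ge0}\big(e\rho(2\pi/\theta)^{d/2}\Gamma(D)\big)^k\frac{t^{kD}}{\Gamma(kD+1)}\le\exp\big(C(\rho\theta^{-d/2})^{1/D}t\big),
\]
where we used $\Gamma(kD+1)\ge(k!)^D$. Hence $\E S\le C(\rho\theta^{-d/2})^{1/D}t$.

For $j\ge0$, the points with $2^j\le1+\xi^2<2^{j+1}$ have intensity $\rho_j\le C2^{-j(d+3/2)}$. Define $S_j$ from these points with $\theta_j=2^{-j-3}(j+1)^{-2}$. Then $\Lambda(t)\le\sum_j2^{j+1}S_j$, and $\sum_j2^j(\rho_j\theta_j^{-d/2})^{1/D}<\infty$.
\end{proof}

Apply the lemma to paths starting at $(-n,0)$, $n\in\N$. It shows that, almost surely, paths with bounded endpoints and bounded action have bounded kinetic energy, so they can reach only finitely many Poisson points. Hence minimizers exist, they are broken lines with corners at Poisson points, and $A(s,y;t,x)$ is continuous in $x$. For fixed $s<t$, it is almost surely continuous in $(y,x)$.

Moreover, \emph{the minimizer between any two Poisson points is almost surely unique}. Indeed, if a point belongs to only one of two sequences of Poisson points with the same endpoints, then the difference of their actions is a nonconstant polynomial in the position of that point. So the Mecke formula excludes ties.

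The function $-\E A_t$ is nonnegative, superadditive and at most $Ct$. Therefore $g$ exists and $-\E A_t\le gt$. For a path on $[s,t]$, put
\[
X(\gamma)=-A(\gamma)-g(t-s),\qquad Y(\gamma)=X(\gamma)+\frac{|\gamma(t)-\gamma(s)|^2}{2(t-s)}.
\]
Let $X(p;q)$ and $Y(p;q)$ be their maxima over paths between space-time points $p$ and $q$. Write $X_t=X(0,0;t,0)$ and $h(t)=\E X_t^-$. Since $\E X_t\le0$, we have $\E X_t^+\le h(t)$. So \eqref{eq:fluct} says that $h(t)/t^a$ is unbounded as $t\to\infty$.

We will repeatedly use three properties of $Y$. First, the shears $(t,x)\mapsto(t+t_0,x+x_0+vt)$ and time reflection preserve the law of $\omega$. Shears also preserve the law of the whole field $Y$. In particular, $Y(s,x;t,y)$ has the law of $X_{t-s}$ and is stationary in $(x,y)\in\R^{2d}$. Second, the straight path gives
\begin{equation}\label{eq:straight}
Y(s,x;t,y)\ge-g(t-s).
\end{equation}
Third, let $p_0,\dots,p_k$ have increasing times, let $\pi$ be the broken line through them, and let $\pi_0$ be the chord from $p_0$ to $p_k$. Then
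\begin{equation}\label{eq:super}
Y(p_0;p_k)\ge\sum_iY(p_i;p_{i+1})-\Ec(\pi-\pi_0),
\end{equation}
with equality if the points lie on a minimizer.

\begin{lemma}\label{lem:upper-h}
We have $h(t)\le Ct^{(d+1)/(d+2)}$ for all $t>0$.
\end{lemma}

\begin{proof}
Let $\gamma$ be a minimizer for $A_t$. Since $A_t\le0$,
\[
\Ec(\gamma)\le\sum(1+\xi_i^2)\le\Lambda(t)+\Ec(\gamma)/2,
\]
so both $\Ec(\gamma)$ and the sum are at most $2\Lambda(t)$. The Poincar\'e inequality \cite[Chapter 18]{LP}, combined with the Mecke formula, states that an integrable functional $F$ has variance at most $\E\sum_{\eta\in\omega}(F(\omega)-F(\omega\setminus\{\eta\}))^2$. Deleting a point changes $A_t$ only if the point is on $\gamma$, and then by at most its mark. Thus $\operatorname{Var}X_t\le Ct$.

Let $\theta=(d+1)/(d+2)$, $t\ge1$, $\ell=t^\theta$, and $e(t)=-\E X_t\ge0$. Let $z\in\ell\Z^d$ be nearest to the position at time $t$ of a minimizer for $A_{2t}$. Continuing its two halves by straight segments, we get
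\[
X_{2t}\le Y(0,0;t+\ell,z)+Y(t-\ell,z;2t,0)+C\ell.
\]
The bound on the kinetic energy gives $|z|\le Ct$ with probability at least $3/4$. There are at most $C(t/\ell)^d$ such $z$. By Chebyshev's inequality, with probability at least $3/4$, the variable $X_{2t}$ and all the corresponding values of $Y$ are within $C(t(t/\ell)^d)^{1/2}=C\ell$ of their means. Hence $2e(t+\ell)\le e(2t)+C\ell$.

For $s=t+\ell$ and $s'=2t$, this gives $e(s)/s\le e(s')/s'+Cs^{\theta-1}$, and $s'\ge3s/2$ if $s$ is large. Iterating and using $e(s)/s\to0$, we get $e(s)\le Cs^\theta$ for large $s$. The variance bound and \eqref{eq:straight} complete the proof.
\end{proof}

\begin{lemma}\label{lem:tail}
Condition \eqref{eq:tail} implies \eqref{eq:fluct}.
\end{lemma}

\begin{proof}
There are arbitrarily large $r$ with $\nu(r,\infty)\ge r^{-q-1}$. Let $B_i$ be the event that $[3i+1,3i+2]\times\{|x|\le1\}$ contains a point with mark greater than $r$. Put $p=\Pp(B_i)$, $n=\lfloor1/(4p)\rfloor\le Cr^{q+1}$, and $h^*=\sup_{t\le3n}h(t)$.

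For $0\le i<n$, let $B_i'$ be the event that no other $B_j$, $0\le j<n$, occurs and that $X(0,0;3i,0)$ and $X(3i+3,0;3n,0)$ are at least $-4h^*$ (an empty interval contributes $0$). Then $B_i'$ is independent of $B_i$ and $\Pp(B_i')\ge1/4$. The events $B_i\cap B_i'$ are disjoint, and each implies $X_{3n}\ge r-C-8h^*$. For large $r$, their union has probability at least $1/20$. Since $\E X_{3n}^+\le h^*$, we obtain $28h^*\ge r-C$. So any $a<1/(q+1)$ will do.
\end{proof}

From now on we assume \eqref{eq:fluct}. Fix $b\in(\frac{d+1}{d+2},1)$ and $a\in(0,b)$ for which \eqref{eq:fluct} holds, and put $\varrho(t)=\max(t^a,t^b)$. By \emph{rescaling by $(n,H)$} we mean the map
\[
(t,x,\xi)\mapsto(t/n,\ x/\sqrt{nH},\ \xi/H).
\]
It produces a model of the same kind with another $\nu$. It divides all actions by $H$ and replaces $h(t)$ by $h(nt)/H$. We call a model \emph{normalized} if $h\le\varrho$. Since $\varrho(nt)\le\varrho(n)\varrho(t)$, a normalized model stays normalized after rescaling by $(n,\varrho(n))$, for any $n>0$.

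\begin{lemma}\label{lem:peaks}
There is a sequence of times $m\to\infty$, with $h(m)\to\infty$, such that the model rescaled by $(m,4h(m))$ is normalized.
\end{lemma}

\begin{proof}
Given a large $T$, choose $t_1\le T$ at which $h(t)/t^a$ is at least half its supremum over $(0,T]$. As $T\to\infty$, both $t_1$ and $h(t_1)$ tend to infinity. By Lemma~\ref{lem:upper-h}, we can choose $m\ge t_1$ at which $h(t)/t^b$ is at least half its supremum over $[t_1,\infty)$. For $t\ge t_1$, we have $h(t)\le2h(m)(t/m)^b$. For $t\le t_1$, we have $h(t)\le2h(t_1)(t/t_1)^a\le4h(m)(t/m)^a$.
\end{proof}

In the rest of this section the model is normalized. \emph{From here on, constants depend only on $d,a,b$ and on explicitly indicated parameters, and not on $\nu$.} Put $\beta=2b/(1+b)\in(b,1)$ and $\kappa=(1-\beta)/(d+2)$.

\begin{lemma}\label{lem:sup}
For $1\le t\le L$ and $\lambda\ge1$,
\[
\Pp\Big(\sup_{|x|^2,|y|^2\le tL}Y(0,x;t,y)>\lambda L^{1-\kappa}\Big)\le C\lambda^{-1}L^{-\kappa}.
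\]
\end{lemma}

\begin{proof}
Let $R=3L$ and $S=\sup_{|x|,|y|\le R}X(0,x;t,y)$. Choose a maximizing pair $(x,y)$ measurably from the forcing during $[0,t)$. For any $m>0$,
\[
X(-m,0;t+m,0)\ge X(-m,0;0,x)+S+X(t,y;t+m,0).
\]
The left side has nonpositive mean, and the forcing outside $[0,t)$ is independent of $(x,y)$. Therefore $\E S\le2h(m)+R^2/m$. Taking $m=R^{2/(1+b)}$ and using $\E S^-\le h(t)$, we get $\E S^+\le CL^\beta$.

Cover the range of $y-x$ in the statement by $CL^{\kappa d/2}$ balls of radius $(tL^{1-\kappa})^{1/2}$ centered in that range. A shear moves any one center to the origin. After the shear, $|x|,|y|\le R$ and $Y\le X+L^{1-\kappa}/2$. So the probability in question is at most $CL^{\kappa d/2}L^\beta/(\lambda L^{1-\kappa})\le C\lambda^{-1}L^{-\kappa}$.
\end{proof}

\begin{lemma}\label{lem:inf}
Let $R\ge2$ and $J\ge C\log R$. With probability at least $1-2^{-J/2}$,
\[
Y(s,x;t,y)\ge-CJ^2\quad\text{for all }0\le s<t\le1,\ |x|,|y|\le R.
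\]
\end{lemma}

\begin{proof}
We first find a constant $R_0$ such that, for each $t\in(0,1]$,
\begin{equation}\label{eq:tube}
\Pp\big(\exists\,\gamma\text{ from }(0,0)\text{ to }(t,0):\ X(\gamma)\ge-10,\ \sup|\gamma|\le R_0\big)\ge1/2.
\end{equation}
We have $\Pp(X_t<-10)\le1/10$. Suppose that $X_t\ge-10$ and that a minimizer leaves the ball of radius $R_0$. At some rational time $\tau\in(0,t)$, it is at a point $z$ with $R_0\le|z|\le2R_0$, and one of $X(0,0;\tau,z)$, $X(\tau,z;t,0)$ is at least $-5$. By time reflection, it suffices to bound the probability that $X(0,0;\tau,z)\ge-5$ for some such $z$ and some $\tau$ in a given finite subset of $(0,1)$, uniformly in the subset.

Take the first such $\tau$, and choose $z$ from the forcing before $\tau$. With conditional probability at least $1/2$, we have $X(\tau,z;1,z)\ge-2$, and then $Y(0,0;1,z)\ge R_0^2/2-7$. By Lemma~\ref{lem:sup} with $L=4R_0^2$, the probability of this tends to $0$ as $R_0\to\infty$. This proves \eqref{eq:tube}.

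Fix an integer $r\ge3$ with $ra\ge2$. Say that a pair of points has level $j$ if their time difference is in $(2^{-j-1},2^{-j}]$, and put $w_j=2^{-j(1+a)/2}$. Consider two points of the grid $2^{-j-r-1}\Z\times w_j\Z^d$ whose time difference is in $(0,2^{-j}]$. Translate this pair in space by $3iR_0w_je_1$, for $i=1,\dots,\lceil J(j+1)\rceil$. Call a translate \emph{open} if its points are joined by a path with $Y(\gamma)\ge-10\cdot2^{-ja}$ that stays within $R_0w_j$ of the chord.

Apply \eqref{eq:tube} after a shear and rescaling by $(2^{-j},2^{-ja})$. Each translate is open with probability at least $1/2$. These events are independent, because the tubes are disjoint. Let $C_1$ be a large constant. The probability that, for some $j\ge0$, some such grid pair in $[0,1]\times\{|x|\le R+C_1J\}$ has no open translate is at most
\[
\sum_{j\ge0}\big(C2^j(R+J)\big)^{2d+2}\,2^{-J(j+1)}\le2^{-J/2}.
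\]

Suppose that this does not happen, and let $(p,q)$ have level $j$. Take grid points within $\sqrt d\,w_j$ of its chord, at times chosen so that the initial and final gaps have level $j+r$. Let $(p',q')$ be an open translate of this grid pair. By \eqref{eq:super},
\[
Y(p;q)\ge Y(p;p')+Y(q';q)-CJ^2(j+1)^22^{-ja}.
\]
Start with a pair as in the statement and iterate on the two gaps. All points used stay in the region above, since $\sum_j(j+1)w_j<\infty$. The total loss is at most
\[
CJ^2\sum_{i\ge0}2^i(j+ir+1)^22^{-(j+ir)a}\le CJ^2.
\]
By \eqref{eq:straight}, the gaps left after $i$ steps contribute at least $-g2^{i-j-ir}$, which tends to $0$.
\end{proof}

Let $\Xi$ be the least number such that
\begin{equation}\label{eq:Xi}
|Y(s,x;t,y)|\le\Xi\,\Big(N+\frac{|x|^2+|y|^2}{N}\Big)^{1-\kappa}
\end{equation}
for all $N\ge1$, all $x,y\in\R^d$, and all $s,t\in[-N,N]$ with $t-s\ge N/8$.

\begin{lemma}\label{lem:Xi}
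We have $\Pp(\Xi>\lambda)\le C/\lambda$.
\end{lemma}

\begin{proof}
We may assume that $\lambda$ is large. For powers of two $1\le N\le L$, consider the event that, for all $|x|^2,|y|^2\le NL$ and $-N\le s<t\le N$,
\[
Y(-N,x;N,y)\le\lambda L^{1-\kappa},\qquad Y(s,x;t,y)\ge-\lambda L^{1-\kappa}.
\]
It fails with probability at most $C\lambda^{-1}L^{-\kappa}$. For the first inequality, this is Lemma~\ref{lem:sup}. For the second, rescale by $(2N,(2N)^b)$ and use Lemma~\ref{lem:inf} with $R=2L$ and $J=c(\lambda L^{1-\kappa-b})^{1/2}$, noting that $1-\kappa>b$. So all these events hold with probability at least $1-C/\lambda$.

Given $N,s,t,x,y$ as in \eqref{eq:Xi}, round $N$ up to a power of two and extend the chord to the times $\pm N$. The new endpoints have norm at most $C(|x|+|y|)$. Take $L$ comparable to $N+(|x|^2+|y|^2)/N$ and large enough to accommodate them. The lower bound on $Y(s,x;t,y)$ is immediate. Applying \eqref{eq:super} along the extended chord gives $Y(s,x;t,y)\le3\lambda L^{1-\kappa}$. Thus $\Xi\le C\lambda$.
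\end{proof}

The last lemma of this section is a deterministic straightness estimate.

\begin{lemma}\label{lem:straight}
Suppose that \eqref{eq:Xi} holds with $\lambda$ in place of $\Xi$ whenever $t\le t_0$. Let $p=(t_0-T,y)$, $u\in\R^d$, $\max(1,|t_0|)\le s\le T/2$, and $B=1+|u|/s+|y|/T$. Then, with $C=C(\lambda)$, every minimizer $\gamma$ from $p$ to $(t_0,u)$ satisfies
\begin{equation}\label{eq:slope}
\Big|\frac{\gamma(t_0-s)-u}{s}-\frac{y-u}{T}\Big|\le Cs^{-\kappa/2}B^{1-\kappa}.
\end{equation}
Moreover,
\begin{equation}\label{eq:profile}
|X(p;t_0,u)-X(p;t_0,0)|\le|u|\Big(\frac{|y|}T+\frac{|u|}s+Cs^{-\kappa/2}B^{1-\kappa}\Big)+C(sB^2)^{1-\kappa}.
\end{equation}
\end{lemma}

\begin{proof}
Take a geometric progression $s=s_0<\dots<s_k=T$ with ratio in $[2,4]$. Put $v_j=(\gamma(t_0-s_j)-u)/s_j$ and $v_*=\max_j|v_j|$. Apply the equality case of \eqref{eq:super} at the times $t_0-s_{j+1}$, $t_0-s_j$, $t_0$. Bounding the three values of $Y$ by \eqref{eq:Xi} with $N=2s_{j+1}$, we get
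\[
s_j|v_j-v_{j+1}|^2\le C\big(s_j(B+v_*)^2\big)^{1-\kappa}.
\]
Hence $\max_j|v_j-v_k|\le Cs^{-\kappa/2}(B+v_*)^{1-\kappa}$. Since $|v_k|\le B$, this gives $v_*\le CB$, and then \eqref{eq:slope}.

Now let $\{u_1,u_2\}=\{0,u\}$, and let $p'=(t_0-s,u_1+sv_0)$ lie on a minimizer from $p$ to $(t_0,u_1)$. Then
\begin{align*}
X(p;t_0,u_1)-X(p;t_0,u_2)&\le X(p';t_0,u_1)-X(p';t_0,u_2)\\
&\le|v_0||u|+\frac{|u|^2}{2s}+C(sB^2)^{1-\kappa}.
\end{align*}
Estimating $v_0$ by \eqref{eq:slope} proves \eqref{eq:profile}.
\end{proof}

\section{Long-term behavior of minimizers}\label{sec:long}

For $n,w>0$, consider all minimizers that start at a point $(-T,y)$ with $T\ge300n$, $|y|\le wT/(2n)$, and end in $[-n,n]\times\{|x|\le w\}$. Let $E_{n,w}$ be the event that any two of them visit a common Poisson point during $[-3n,-2n)$. Both theorems rest on the following bound.

\begin{lemma}\label{lem:key}
There are sequences $n_k,w_k\to\infty$ with $\inf_k\Pp(E_{n_k,w_k})>0$.
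\end{lemma}

\begin{proof}[Derivation of Theorems~\ref{th:main} and~\ref{th:general} from Lemma~\ref{lem:key}]
By Lemma~\ref{lem:tail}, it suffices to work under \eqref{eq:fluct}. The shear with velocity $v$ preserves minimizers. It adds $v\cdot(x-y)-|v|^2(t-s)/2$ to the action of a path whose image goes from $(s,y)$ to $(t,x)$. So we may take $v=0$. After a rescaling, we may also assume that the model is normalized, so that $\Xi<\infty$ almost surely.

(a) By Fatou's lemma, infinitely many $E_{n_k,w_k}$ occur with positive probability. This implies the following property. For every compact $\Kc$ and every $S$, there are $\delta,T_0>0$ and a bounded interval $I\subset(-\infty,-S)$ such that any two minimizers from $\{(-T,y):T\ge T_0,\ |y|\le\delta T\}$ to $\Kc$ share a Poisson point during $I$. The property is invariant under translations of $\omega$, so by ergodicity it has probability $1$.

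Apply it three times to get disjoint intervals $I_1<I_2<I_3$ preceding $\Kc$, with common $\delta$ and $T_0$. Any two of the minimizers share Poisson points during $I_1$ and $I_3$. By uniqueness, they coincide in between. So all of them coincide on $I_2$, where they visit a Poisson point $o$.

(b) Let $\gamma$ be a one-sided minimizer ending at $(t_0,u)$, and put $v(s)=(\gamma(t_0-s)-u)/s$. Estimate \eqref{eq:slope} with fixed $s$ shows that $v(T)$ stays bounded as $T\to\infty$. It then gives $|v(s)-v(T)|\le Cs^{-\kappa/2}$ for $T\ge2s$, so $v(s)$ converges.

Choose increasing compact sets $\Kc_j$ exhausting space-time, with points $o_j$ from (a) satisfying $o_j\in\Kc_{j+1}$. For $q\in\Kc_i$, join the minimizers from $o_{j+1}$ to $o_j$, $j\ge i$, and a minimizer from $o_i$ to $q$. Call the resulting path $\gamma_q$. Each bounded piece of $\gamma_q$ is part of a minimizer from $(-T,0)$ to $q$ for all large $T$. So $\gamma_q$ is a one-sided minimizer, and \eqref{eq:slope} with $y=0$, $T\to\infty$ shows that its asymptotic velocity is $0$. By (a), every one-sided minimizer with this velocity passes through $o_j$ for all large $j$. Uniqueness between Poisson points gives coalescence.

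(c) If $0,q\in\Kc_j$, then the expression defining $U_0(q)$ equals $A(o_j;q)-A(o_j;0)$ for large $T$. Thus $U_0$ exists and is continuous in $x$. The inequality $U_0(t,x)\le U_0(s,y)+A(s,y;t,x)$ is inherited from $A$, and equality holds at $y=\gamma_{(t,x)}(s)$. Finally, \eqref{eq:profile} with $y=0$, $s=|u|^{1+\kappa}$ and $T\to\infty$ gives $U_0(t,u)-U_0(t,0)=O(|u|^{1-\kappa^2})$.

(d) We may assume that $0\in\Kc$. By \eqref{eq:Xi} and \eqref{eq:basin}, uniformly in $y\in\R^d$ and $(t,x)\in\Kc$,
\[
W_n(y)+A(-T_n,y;t,x)+g(T_n+t)=\frac{|y|^2}{2T_n}+o\Big(T_n+\frac{|y|^2}{T_n}\Big).
\]
So, for large $n$, the infimum over $y$ may be restricted to $|y|\le\delta T_n$, with $\delta$ from (a). Hence $\Phi^{-T_n,t}W_n(x)$ equals $A(o;t,x)$ plus a number independent of $(t,x)\in\Kc$.

By (a), the increments of $U_0$ do not change if $(-T,0)$ is translated by a fixed vector. This gives stationarity. The dependence on the past is clear from the definition. If $U$ is as in the last assertion of the theorem, then \eqref{eq:basin} holds in probability for $T_n=n$ and $W_n=U(-n,\cdot)-U(-n,0)$. So it holds almost surely along a subsequence, and (d) gives $U-U(0,0)=U_0$.
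\end{proof}

It remains to prove Lemma~\ref{lem:key}. We first show that, on the scales of Lemma~\ref{lem:peaks}, the variable $X$ takes positive values of order one, although its mean is nonpositive.

\begin{lemma}\label{lem:gain}
There is $\delta>0$ such that every normalized model with $h(1)=1/4$ satisfies $\Pp(X_t\ge\delta)\ge\delta$ for some $t\in[1/2,2]$.
\end{lemma}

\begin{proof}
For $t\in[1/2,1]$ and small $\eps$, put $Z_\eps(t)=\sup_{|x|,|y|\le\eps}Y(0,x;t,y)$. Join a maximizing pair to $(-\eps,0)$ and $(t+\eps,0)$. Each connection has $Y\ge-\eps^{a/2}$ with conditional probability at least $1-\eps^{a/2}$. So, for all real $\lambda$,
\begin{equation}\label{eq:cell}
\Pp(X_{t+2\eps}\ge\lambda-C\eps^{a/2})\ge(1-2\eps^{a/2})\,\Pp(Z_\eps(t)>\lambda).
\end{equation}
By Lemma~\ref{lem:inf}, $\E(X_1^-)^2\le C$. Since $\E X_1^-=1/4$, it follows that $\Pp(X_1<-1/8)\ge2c_0$ for some $c_0>0$. By \eqref{eq:cell}, we can fix $\eps$ so that $\tau=1-2\eps\ge1/2$ and
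\begin{equation}\label{eq:loss}
\Pp(Z_\eps(\tau)>-1/16)\le1-c_0.
\end{equation}

Let $k$ be a large integer. For $0\le i<k$, let $F_i$ be the event that
\[
Y(i\tau,x;(i+1)\tau,y)\le\frac1k+\frac{|x|^2+|y|^2}{8k^2}\quad\text{for all }x,y.
\]
We claim that $\Pp(F_0^c)>1/(4k)$. Suppose not. Then, with probability at least $1/2$, all $F_i$ occur and $X_{k\tau}\ge-4k^b$. On this event, let $y_i$ be the position at time $i\tau$ of a minimizer for $A_{k\tau}$. We have
\[
X_{k\tau}=\sum_iY_i-Q,\qquad Y_i=Y(i\tau,y_i;(i+1)\tau,y_{i+1}),\qquad Q=\sum_i\frac{|y_{i+1}-y_i|^2}{2\tau}.
\]
Since $|y_i|^2\le2kQ$, we get $Y_i\le1/k+Q/(2k)$. Call $i$ \emph{bad} if $Y_i\le-1/16$, and let $m$ be the number of bad indices. Then
\[
-4k^b\le1-Q/2-m/16.
\]
Thus $Q\le10k^b$ and $m\le80k^b$, and $|y_i|\le k$ if $k$ is large.

Divide the indices into runs of length $j=\lfloor k^{(1-b)/3}\rfloor$, discarding the remainder. For large $k$, some run has no bad index and contributes at most $40jk^{b-1}$ to $Q$. Along this run, $y_i$ varies by at most $(80j^2k^{b-1})^{1/2}\le\eps/2$. So it stays within $\eps$ of one point of a fixed $\eps/2$-net of the ball of radius $k$. By \eqref{eq:loss} and the independence of the slabs, the probability that such a run and net point exist is at most $Ck^{d+1}(1-c_0)^j$. We fix $k$ so that this is less than $1/2$. The contradiction proves the claim.

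By Lemma~\ref{lem:Xi}, there is $R=R(k)$ such that, with probability at least $1-1/(8k)$, the inequality defining $F_0$ holds whenever $\max(|x|,|y|)>R$. Hence $\sup_{|x|,|y|\le R}Y(0,x;\tau,y)>1/k$ with probability at least $1/(8k)$. By covering and stationarity, $\Pp(Z_{\eps'}(\tau)>1/k)\ge c(\eps')>0$ for every small $\eps'$. It remains to use \eqref{eq:cell} with $\eps'$ so small that $C(\eps')^{a/2}\le1/(2k)$.
\end{proof}

The next lemma takes the place of planarity. For $z=(u,u')\in\R^{2d}$, write $Y(z)=Y(0,u;1,u')$. For a path $\gamma$ on $[0,1]$, write $z(\gamma)=(\gamma(0),\gamma(1))$.

\begin{lemma}\label{lem:meet}
Let $K\ge1$. There are $c=c(K)>0$ and a sequence of pairs $(n,H)$, with $n,H\to\infty$, for which the original model rescaled by $(n,H)$ is normalized and has the following property. With probability at least $c$, any two paths on $[0,1]$ satisfying
\begin{equation}\label{eq:competitive}
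Y(\gamma)-|z(\gamma)|^2/K\ge M-K,\qquad\text{where } M=\sup_z\big(Y(z)-K|z|^2\big),
\end{equation}
visit a common Poisson point during $[0,1)$.
\end{lemma}

\begin{proof}
We begin with an arbitrary normalized model. Let $P$ be the probability in question, and let $p(\lambda)=\Pp(M\ge\lambda)$. Since $M\le1+\Xi^{1/\kappa}$, Lemma~\ref{lem:Xi} gives $p(\lambda)\le C\lambda^{-\kappa}$.

Let $G_\lambda$ be the event that some path has $Y(\gamma)-|z(\gamma)|^2/K\ge\lambda$. It is increasing, and it is witnessed by the finitely many points on that path. The van den Berg--Kesten inequality for marked Poisson processes \cite{vdB} states that two increasing events in a bounded region occur disjointly with probability at most the product of their probabilities. Exhausting the slab by bounded regions, we see that two such paths without a common Poisson point exist with probability at most $\Pp(G_\lambda)^2$. On $\{M\ge\lambda+K\}$, every path satisfying \eqref{eq:competitive} witnesses $G_\lambda$. Therefore
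\begin{equation}\label{eq:BK}
P\ge p(\lambda+K)-\Pp(G_\lambda)^2.
\end{equation}

Fix $\eta\in(0,1/2)$ with $(1+3\eta)^{1/(1-b)}<3/2$, and let $\lambda\ge1$. On $G_\lambda$, there are $i\ge0$ and $z$ with $|z|^2\le K2^{i+1}\lambda$ and $Y(z)\ge2^i\lambda$. Cover this range of $z$ by $C(K)$ balls of radius $(\eta2^i\lambda/K)^{1/2}$. By stationarity, $Y$ reaches $2^i\lambda$ in any one of them with probability at most $p((1-\eta)2^i\lambda)$. This is bounded both by $p((1-\eta)\lambda)$ and by $C2^{-i\kappa}$. Hence
\begin{equation}\label{eq:compare}
\Pp(G_\lambda)\le C(K)\,p((1-\eta)\lambda)^{9/10}.
\end{equation}

Put $\lambda_i=\lambda_0(1+3\eta)^i$, and use \eqref{eq:BK} and \eqref{eq:compare} with $\lambda=\lambda_i/(1-\eta)$. If $\lambda_0=\lambda_0(K)$ is large enough, then $p(\lambda_0)\le e^{-1}$ and
\[
P\ge p(\lambda_{i+1})-\tfrac12p(\lambda_i)^{3/2},\qquad i\ge0.
\]
If $p(\lambda_I)>\exp(-(3/2)^I)$, then $p(\lambda_{i+1})\ge p(\lambda_i)^{3/2}$ for some $i<I$. So, in every normalized model and for every $I$,
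\begin{equation}\label{eq:dichotomy}
p(\lambda_I)>\exp\big(-(3/2)^I\big)\quad\Longrightarrow\quad P\ge p(\lambda_I)/2.
\end{equation}

Take $\delta$ from Lemma~\ref{lem:gain} and put $k=\lceil(2\lambda_I/\delta)^{1/(1-b)}\rceil$. By the choice of $\eta$, we can fix $I=I(K)$ so that $\delta^k>\exp(-(3/2)^I)$. Each rescaled model of Lemma~\ref{lem:peaks} has $h(1)=1/4$. Concatenating $k$ independent pieces, we get $\Pp(X_{kt}\ge k\delta)\ge\delta^k$ in that model, for some $t\in[1/2,2]$. Rescale it further by $(kt,(kt)^b)$. The result is normalized, and with probability at least $\delta^k$ it satisfies
\[
M\ge X_1\ge\delta k^{1-b}/2\ge\lambda_I.
\]
By \eqref{eq:dichotomy}, $P\ge\delta^k/2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
Consider a normalized model. Let $F$ be the event that \eqref{eq:Xi} holds with $\lambda_*$ in place of $\Xi$ whenever $t\le0$ or $s\ge1$. By Lemma~\ref{lem:Xi}, we can choose the constant $\lambda_*$ so that $\Pp(F)\ge1/2$. The event $F$ is independent of the forcing during $[0,1)$.

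We claim that there is $K=K(d,a,b)$ with the following property. On $F$, let $\gamma$ be the restriction to $[0,1]$ of a minimizer from $p=(-T,y)$ to $q=(t,x)$, where
\begin{equation}\label{eq:range}
T\ge200,\qquad|y|\le T,\qquad2\le t\le4,\qquad|x|\le1.
\end{equation}
Then $\gamma$ satisfies \eqref{eq:competitive}.

Indeed, $\gamma$ maximizes $Y(\gamma)+\Psi(z(\gamma))$, where
\[
\Psi(u,u')=X(p;0,u)-X(p;0,0)-\tfrac12|u'-u|^2+X(1,u';q).
\]
On $F$, estimate \eqref{eq:profile} with $s=100$ and estimate \eqref{eq:Xi} with $N=4$ give
\begin{gather*}
|X(p;0,u)-X(p;0,0)|\le C+|u|^2/40,\\
-C-C|u'|^2\le X(1,u';q)\le C-|u'|^2/8.
\end{gather*}
Since $|u'-u|^2/2+|u'|^2/8\ge(|u|^2+|u'|^2)/20$, we obtain
\[
-C-C|z|^2\le\Psi(z)\le C-|z|^2/40.
\]
This proves the claim.

Now take $(n,H)$ from Lemma~\ref{lem:meet} for this $K$. In the rescaled model, the event of that lemma is independent of $F$. So, with probability at least $c(K)/2$, any two minimizers with endpoints as in \eqref{eq:range} share a Poisson point during $[0,1)$. Shifting time by $-3$ and undoing the rescaling, we get $\Pp(E_{n,\sqrt{nH}})\ge c(K)/2$.
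\end{proof}

\section{Discussion}\label{sec:discussion}

The outer structure of the proof is that of \cite{BL}, which follows \cite{Zil}. A channel that captures trajectories appears with probability bounded below on arbitrarily large scales, and Fatou's lemma and ergodicity give an almost sure statement. In those papers the channels are built into the environment and destroy straightness. Here the environment has no correlations, and the channel is a path of exceptionally low action.

Several ingredients have precedents. The van den Berg--Kesten inequality is used in \cite{GHZ} to obtain coalescence under upper tail conditioning in exactly solvable planar models, where sharp tail estimates are available. Improving one tail by concatenation and the other by disjoint routes is familiar from \cite{Kes,GH}. Lemma~\ref{lem:upper-h} is in the spirit of \cite{Ale}, and Lemma~\ref{lem:straight} follows \cite{New,HN}. The scales in Lemma~\ref{lem:peaks} are P\'olya peaks; record scales are used for planar first passage percolation in \cite{BSS}. The main new points are Lemmas~\ref{lem:sup} and~\ref{lem:gain}, which control the action on its own unknown scale with no logarithmic loss, and \eqref{eq:dichotomy}, which turns any tail heavier than doubly exponential into intersections.

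Large marks play no role after Lemma~\ref{lem:tail}. In particular, we never assume that they dominate the action. For lighter tails, Theorem~\ref{th:general} leaves only one way for the principle to fail: $\E|A_t+gt|$ would have to grow more slowly than every power of $t$.

We use exact shear invariance, so other Hamiltonians are not covered, and we do not treat positive viscosity. Finally, the scales in Lemma~\ref{lem:peaks} may be very sparse, so the proof gives no bound on the tail of the coalescence time.

\end{document}
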